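# Yau's pinching constant and the sphere theorem in high even dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed simply connected Riemannian manifold of even dimension $n\ge100$ with $\sec\ge1$ and $\mathrm{Scal}<n(n+2)$ is homeomorphic to a sphere. The constant is sharp. This answers the globally pinched form of Yau's pinching problem in these dimensions. We also prove a sphere theorem in all dimensions that bounds only the average scalar curvature, and a pointwise differentiable sphere theorem with pinching of the optimal order.

## 1. Introduction

All manifolds are closed and connected.

Li and Wang [LW] proved a sphere theorem for Lagrangian submanifolds whose hypothesis is, by the Gauss equation, a pinching of the scalar curvature. Following Gu and Xu, they deduce a sign for the isotropic curvature and apply the Ricci flow. The intrinsic question behind this line of work is Problem 12 of Yau [Y]: can the maximal sectional curvature in the quarter-pinching theorem be replaced by the scalar curvature? In the sharp formulation of [GX], a simply connected $M^n$ satisfying
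$$\sec>\frac{\mathrm{Scal}}{n(n+2)}\tag{Y}$$
should be homeomorphic to $S^n$. The space $\mathbb{CP}^{n/2}$ has $\min\sec=1$ and $\mathrm{Scal}=n(n+2)$, so the constant cannot be improved for even $n$.

The best previous results, all under pointwise hypotheses, are as follows.

- Costa and Ribeiro [CR] settled $n=4$, and Xu and Gu [XG] settled the Einstein case.
- Gu and Xu [GX] proved a differentiable sphere theorem with denominator $n^2-n+6$. X. Li obtained the topological conclusion with $n^2-n+12$ (see [LMP, §1]). Ge [Ge] upgraded this to a diffeomorphism, and showed that no larger denominator forces nonnegative isotropic curvature algebraically.
- Under (Y) itself, Ge [Ge] proved $b_2=0$. Li, Matinpour and Petersen [LMP] proved that $M$ is a rational homology sphere, and pointed out that this does not exclude torsion.

Thus, when $\min\sec=1$, the known general sphere theorems let $\mathrm{Scal}$ exceed $n(n-1)$ by $12$, while Yau's problem asks for $3n$. We reach $3n$.

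**Theorem A.** *Let $M$ be simply connected, of even dimension $n\ge100$, with $\sec\ge1$. If $\mathrm{Scal}<n(n+2)$, then $M$ is homeomorphic to $S^n$. If $\mathrm{Scal}\le n(n+2)$, then $M$ is homeomorphic to $S^n$ or isometric to $\mathbb{CP}^{n/2}$ with its Fubini–Study metric.*

Write $\nu(M)=\mathrm{Vol}(M)/\mathrm{Vol}(S^n)$, and let $\bar\sigma$ be the average of $\mathrm{Scal}-n(n-1)$ over $M$. The next two theorems hold for both parities of $n$.

**Theorem B.** *Let $M$ be simply connected, with $n\ge3$ and $\sec\ge1$.*

1. *We have $\nu(M)\ge1-\dfrac{\bar\sigma}{2(n-1)}$.*
2. *If $\bar\sigma<\dfrac{2(n-1)}{1+\sqrt{\pi/(2n)}}$, then $M$ is homeomorphic to $S^n$.*
3. *If $n\ge31$, $\mathrm{Scal}<n(n+2)$ and $\bar\sigma\le2n-3$, then $M$ is homeomorphic to $S^n$.*

Parts 1 and 2 require no pointwise upper curvature bound. Round spheres of curvature close to $1$ show that the coefficient in part 1 is optimal.

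**Theorem C.** *Let $n\ge4$. If $\sec\ge\left(1-\frac1{12n}\right)\frac{\mathrm{Scal}}{n(n-1)}>0$ at each point, then $M$ is diffeomorphic to a spherical space form.*

By the example of $\mathbb{CP}^{n/2}$, the order $1/n$ is optimal. The sphere theorems of [GX, Ge] have order $1/n^2$, and Theorem C improves on them for $n\ge145$.

**Scope.** Theorems A and B use global pinching, as the Berger–Klingenberg theorem does: the scalar curvature is compared with the minimum of $\sec$ over all of $M$. The formulation in [GX, LMP] compares them point by point. We do not obtain the sharp constant in that pointwise form, in odd dimensions, or for $5\le n<100$.

**Method.** Theorem A follows from two incompatible volume bounds. The Chern–Gauss–Bonnet formula gives a lower bound (§3). Torsion in homology forces almost every pair of points to be joined by a geodesic of index between $\frac25(n-1)$ and $\frac45(n-1)$. Such geodesics have exponentially small total Jacobian, which gives an upper bound (§5).

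## 2. Notation and rational homology

Let $I_{ijkl}=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}$. Throughout, $E$ is an algebraic curvature tensor with nonnegative sectional curvature, and $\sigma=\mathrm{Scal}(E)$. On a manifold with $\sec\ge1$ we take $E=R-I$. Then $\mathrm{Scal}\le n(n+2)$ means $\sigma\le3n$.

We use the Bianchi identity in the form
$$E_{ilkj}-E_{iklj}=E_{ijkl}.\tag{1}$$
In an orthonormal basis put $K_{ij}=E_{ijij}\ge0$. Since $\sigma=2\sum_{i<j}K_{ij}$,
$$0\le\mathrm{Ric}_E\le\sigma/2.\tag{2}$$
The Jacobi operator $(E_v)_{jl}=\sum E_{ijkl}v_iv_k$ is positive semidefinite. For a symmetric matrix $h$ put $(\mathring Eh)_{ik}=\sum E_{ijkl}h_{jl}$. In an eigenbasis of $h$,
$$|\langle\mathring Eh,h\rangle|=\Big|\sum K_{ij}h_ih_j\Big|\le\sum_i(\mathrm{Ric}_E)_{ii}\,h_i^2.\tag{3}$$

**Theorem 2.1** ([LMP, Theorems 1.1 and 1.5]). *Let $M$ be simply connected, with $n\ge4$ and $\sec\ge1$. If $\sigma<3n$, then $M$ is a rational homology sphere. If $\sigma\le3n$, then $M$ is a rational homology sphere or is isometric to $\mathbb{CP}^{n/2}$.*

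The second statement is used only for the borderline case of Theorem A. For completeness we prove the first, by a variant of the averaging and duality argument of [LMP].

*Proof.* On a $d$-form $\omega$, the Weitzenböck term of $E$ is $\mathcal W=\rho-\beta$, where
$$\rho=\sum(\mathrm{Ric}_E)_{ij}\langle\iota_i\omega,\iota_j\omega\rangle,\qquad\beta=\tfrac12\sum E_{ijkl}\langle\iota_j\iota_i\omega,\iota_l\iota_k\omega\rangle.$$
For a standard Gaussian vector $v$, Wick's formula and (1) give
$$0\le\mathbb E\sum(E_v)_{ij}\langle v\wedge\iota_i\omega,v\wedge\iota_j\omega\rangle=(n+2)\rho-(d-1)\rho-3\beta=3\mathcal W+(n-d)\rho.$$
Applied to $*\omega$, this gives $3\mathcal W+d(\sigma|\omega|^2-\rho)\ge0$. Eliminating $\rho$ yields $3n\mathcal W\ge-d(n-d)\sigma|\omega|^2$. The Weitzenböck term of $I+E$ is therefore at least $d(n-d)(1-\frac\sigma{3n})|\omega|^2$, and Bochner's argument applies. ∎

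## 3. The Gauss–Bonnet integrand

Let $n=2m$, and define
$$\mathrm{pf}(R)=\frac1{2^mn!}\sum_{\alpha,\beta\in S_n}\mathrm{sgn}(\alpha\beta)\prod_{j=1}^mR_{\alpha(2j-1)\alpha(2j)\beta(2j-1)\beta(2j)}.$$
Then $\mathrm{pf}(I)=1$, and the Chern–Gauss–Bonnet formula reads
$$\int_M\mathrm{pf}(R)=\tfrac12\chi(M)\,\mathrm{Vol}(S^n).\tag{4}$$

**Proposition 3.1.** *If $E$ has nonnegative sectional curvature, then*
$$|\mathrm{pf}(I+E)|\le\tfrac13(n+1)(n+3)\,e^{\sigma/(6e)}.$$

The proof combines a constrained form of operator scaling [Gu], the Gaussian representation of the Pfaffian [AT], and Slepian's Gaussian interpolation.

*Proof.* **Step 1: scaling.** Minimize $\frac16\langle\mathring EQ,Q\rangle-\log\det Q$ over symmetric matrices with $0<Q\le1$. The first term is nonnegative and the second tends to $+\infty$ as $Q$ degenerates, so a minimizer $Q$ exists.

The variations $Q-\varepsilon vv^T$ give $\mathring EQ\le3Q^{-1}$. In an eigenbasis of $Q$, with eigenvalues $q_i$, varying $q_i$ gives
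$$\sum_jK_{ij}q_iq_j=3\quad\text{whenever }q_i<1.$$
Since $x\ge e\log x$ for $x>0$,
$$\sigma=\sum_{i,j}K_{ij}\ge e\sum_{i,j}K_{ij}q_iq_j\log\frac1{q_iq_j}=6e\log\frac1{\det Q}.\tag{5}$$

Let $F$ and $\tilde R$ be the pullbacks of $E$ and $I+E$ by $Q^{1/2}$. Then $F$ has nonnegative sectional curvature, and $\mathrm{Ric}_F=Q^{1/2}(\mathring EQ)Q^{1/2}\le3$. Moreover,
$$\tilde R_{ijkl}=Q_{ik}Q_{jl}-Q_{il}Q_{jk}+F_{ijkl},\qquad\mathrm{pf}(\tilde R)=\det Q\cdot\mathrm{pf}(I+E).$$
By (5), it suffices to prove $|\mathrm{pf}(\tilde R)|\le(n+1)(n+3)/3$.

**Step 2: a random matrix.** By (3), the quadratic form $(\mathrm{tr}\,h)^2+2|h|^2+\frac23\langle\mathring Fh,h\rangle$ is nonnegative on symmetric matrices. It is therefore the covariance of a centered real symmetric Gaussian matrix $H$. In every orthonormal basis,
$$\mathbb E\,H_{ik}H_{jl}=\delta_{ik}\delta_{jl}+\delta_{ij}\delta_{kl}+\delta_{il}\delta_{jk}+\tfrac13(F_{ijkl}+F_{ilkj}).$$
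Using (1), we obtain
$$\mathbb E(H_{ik}H_{jl}-H_{il}H_{jk})=F_{ijkl},\qquad\mathbb E\,H_{ij}^2=1+2\delta_{ij}-\tfrac13F_{ijij}.\tag{6}$$

Let $z_0$ be an independent standard normal variable, and put $G=z_0Q+H$. Then $\mathbb E(G_{ik}G_{jl}-G_{il}G_{jk})=\tilde R_{ijkl}$. Apply Wick's formula to $\det G=\frac1{n!}\sum\mathrm{sgn}(\alpha\beta)\prod_jG_{\alpha(j)\beta(j)}$. All $(n-1)!!$ pairings contribute equally, and antisymmetrizing within each pair gives
$$\mathbb E\det(z_0Q+H)=(n-1)!!\;\mathrm{pf}(\tilde R).\tag{7}$$

**Step 3: comparison.** Let $Z$ be an independent standard Gaussian vector in $\mathbb R^4$. We claim that every fixed symmetric matrix $S$ satisfies
$$\mathbb E|\det(S+H)|\le\mathbb E\det(S^2+|Z|^2)^{1/2}.\tag{8}$$

For $X$ symmetric and $z\in\mathbb R^4$, put
$$\phi(X,z)=\det(X^2+|z|^2)^{1/2}=\big|\det(X-\sqrt{-1}\,|z|)\big|.$$
Suppose $z\ne0$. Work in an eigenbasis of $X$, with eigenvalues $\lambda_i$, and set
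$$x_i=\frac{\lambda_i}{\lambda_i^2+|z|^2},\qquad y_i=\frac{|z|}{\lambda_i^2+|z|^2}.$$
Differentiating $\log\phi$ twice gives
$$\frac{D_X^2\phi(h,h)}\phi=\Big(\sum x_ih_{ii}\Big)^2+\sum_{i,j}(y_iy_j-x_ix_j)h_{ij}^2,$$
$$\frac{\Delta_z\phi}\phi=\Big(\sum y_i\Big)^2+2\sum y_i^2+4\sum x_i^2.$$
For fixed $(X,z)$ put $\mathcal L\phi=\mathbb E\,D_X^2\phi(H,H)$. By (6),
$$\frac{\mathcal L\phi}\phi=\Big(\sum y_i\Big)^2+2\sum y_i^2+\sum F_{ijij}x_ix_j-\frac13\sum F_{ijij}y_iy_j.$$
The last sum is nonnegative, and the preceding one is at most $3\sum x_i^2$ by (3). Hence $\mathcal L\phi\le\Delta_z\phi$.

For $0<t<1$, Gaussian integration by parts now gives
$$\frac d{dt}\mathbb E\,\phi\big(S+\sqrt t\,H,\sqrt{1-t}\,Z\big)=\tfrac12\mathbb E(\mathcal L\phi-\Delta_z\phi)\le0.$$
The singularity at $z=0$ contributes nothing. Indeed, the first and second derivatives of $\phi$ are $O(\phi/|z|)$ and $O(\phi/|z|^2)$. They are therefore integrable in $\mathbb R^4$, and the boundary term on $|z|=\varepsilon$ is $O(\varepsilon^2)$. The expectation is continuous on $[0,1]$, so (8) follows.

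Finally, (7), (8) and $0<Q\le1$ give
$$(n-1)!!\,|\mathrm{pf}(\tilde R)|\le\mathbb E(z_0^2+|Z|^2)^m=5\cdot7\cdots(n+3).$$
This is the required bound. ∎

## 4. Counting geodesics

In this section $n\ge3$ and $\sec\ge1$. Averaged counts of geodesics go back to Berger and Bott; see [P]. Averaging curvature along the geodesic flow goes back to Hopf, Green and Berger, and was used for upper volume bounds by Kwong [K].

Call $(p,q)$ *generic* if $q$ is not conjugate to $p$ along any geodesic. Almost every pair is generic. For such a pair there are finitely many geodesics from $p$ to $q$ below any given length. The path space $\Omega_{p,q}\simeq\Omega M$ has the homotopy type of a CW complex with one $k$-cell for each geodesic of index $k$, attached in order of length [Mi, §§16–17]. A geodesic longer than $\pi$ has index at least $n-1$.

For $v$ in the unit tangent bundle $SM$, let $\gamma_v$ be its geodesic. In a parallel frame of $\dot\gamma_v^\perp$, put $P(u)=E_{\dot\gamma_v(u)}$. Let $J_v$ solve
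$$J''+(1+P)J=0,\qquad J(0)=0,\quad J'(0)=1.$$
Write $\mathbb E_v$ for the average over $SM$ in the Liouville measure, which is invariant under the geodesic flow. Put $w_n=\int_0^\pi\sin^{n-1}t\,dt$. Since $w_nw_{n+1}=2\pi/n$ and $w_n\ge w_{n+1}$, we have $w_n\ge\sqrt{2\pi/n}$.

For measurable $\mathcal G\subset SM\times(0,\pi]$, let $N_{\mathcal G}(p,q)$ count the geodesics from $p$ to $q$ whose initial vector and length lie in $\mathcal G$. Let $\overline N_{\mathcal G}$ be its average over $M\times M$. The area formula for $\exp_p$, integrated over $p$, gives
$$\nu(M)\,\overline N_{\mathcal G}=\frac1{w_n}\int_0^\pi\mathbb E_v\big[|\det J_v(t)|\,\mathbf 1_{\mathcal G}(v,t)\big]\,dt.\tag{9}$$

For $0<t<\pi$ define
$$\tau(v,t)=\int_0^t\sin u\,\sin(t-u)\,\mathrm{Ric}_E(\dot\gamma_v(u),\dot\gamma_v(u))\,du,$$
$$a(t)=\int_0^t\sin u\,\sin(t-u)\,du=\tfrac12(\sin t-t\cos t).$$
By invariance of the measure, $\mathbb E_v\tau=a(t)\bar\sigma/n$.

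The next lemma combines the Birman–Schwinger principle with the Gelfand–Yaglom formula.

**Lemma 4.1.** *For $0<t<\pi$ there are numbers $\mu_1\ge\mu_2\ge\dots\ge0$ such that*
$$\sum\mu_i=\frac{\tau(v,t)}{\sin t},\qquad\det J_v(t)=\sin^{n-1}t\,\prod(1-\mu_i),$$
*and the index of $\gamma_v|_{[0,t]}$ is the number of $\mu_i$ greater than $1$.*

*Proof.* The Dirichlet operator $L=-d^2/du^2-1$ on $[0,t]$ is positive, and its inverse is of trace class. Let $\mu_i$ be the eigenvalues of $L^{-1/2}PL^{-1/2}\ge0$. The index form is the quadratic form of $L-P$, which gives the statement on the index. On the diagonal, the Green kernel of $L$ is $\sin u\sin(t-u)/\sin t$, which gives the trace.

For the determinant, let $J_\zeta(s,u)$ solve $J''+(1+\zeta P)J=0$ in $s$, with value $0$ and derivative $1$ at $s=u$. Variation of constants gives
$$\partial_\zeta J_\zeta(t,0)=-\int_0^tJ_\zeta(t,u)P(u)J_\zeta(u,0)\,du.$$
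For small $\zeta$, the Green kernel of $L-\zeta P$ is
$$J_\zeta(s,0)J_\zeta(t,0)^{-1}J_\zeta(t,u)-\mathbf 1_{s>u}J_\zeta(s,u).$$
Therefore
$$\partial_\zeta\log\det J_\zeta(t,0)=-\mathrm{tr}\big((L-\zeta P)^{-1}P\big)=\partial_\zeta\log\prod(1-\zeta\mu_i).$$
So the entire functions $\det J_\zeta(t,0)$ and $\sin^{n-1}t\prod(1-\zeta\mu_i)$ agree near $\zeta=0$, and hence at $\zeta=1$. ∎

### Proof of Theorem B, parts 1 and 2

We first observe that
$$\mathbf 1_{\{\mathrm{index}\le1\}}\prod(1-\mu_i)\ge1-\sum\mu_i.\tag{10}$$
For index $0$ this is Weierstrass's product inequality. For index $1$ the product is at least $1-\mu_1$. For higher index the right side is negative.

For $0\le\ell<\pi$, let $N_k^\ell(p,q)$ count the geodesics of index $k$ and length greater than $\ell$. Geodesics of index at most $1$ have length at most $\pi$. Where $\det J_v(t)\ne0$, its sign is $(-1)^{\mathrm{index}}$. So (9), (10) and an integration by parts give
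$$\begin{aligned}w_n\,\nu(M)\,\overline{N_0^\ell-N_1^\ell}&\ge\int_\ell^\pi\Big(\sin^{n-1}t-\frac{\bar\sigma}n\,a(t)\sin^{n-2}t\Big)dt\\&=\Big(1-\frac{\bar\sigma}{2(n-1)}\Big)\int_\ell^\pi\sin^{n-1}t\,dt-\frac{\bar\sigma\,\ell\sin^{n-1}\ell}{2n(n-1)}.\end{aligned}\tag{11}$$
Since $M$ is simply connected, $\Omega_{p,q}$ is connected. Thus $N_0^0-N_1^0\le1$ for generic pairs, and taking $\ell=0$ proves part 1.

Suppose $M$ is not homeomorphic to $S^n$. By the Grove–Shiohama diameter theorem [GS], $\mathrm{diam}\,M\le\pi/2$. For almost every pair, the connected space $\Omega_{p,q}$ is then obtained from the *nonempty* sublevel set of length at most $\pi/2$ by attaching the cells of the longer geodesics. Hence $N_0^{\pi/2}\le N_1^{\pi/2}$. Taking $\ell=\pi/2$ in (11) gives
$$\bar\sigma\ge\frac{2(n-1)}{1+\pi/(nw_n)}\ge\frac{2(n-1)}{1+\sqrt{\pi/(2n)}}.$$
This proves part 2. ∎

## 5. Torsion forces small volume

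**Proposition 5.1.** *Let $M^n$, $n\ge6$, be a simply connected rational homology sphere with $\sec\ge1$ and $\mathrm{Scal}\le n(n+2)$. If $M$ is not homeomorphic to $S^n$, then*
$$\nu(M)\le12\,n\,(0.71)^n.$$

Let $\mathcal G$ be the set of $(v,t)$ for which the index of $\gamma_v|_{[0,t]}$ lies in $[\frac25(n-1),\frac45(n-1)]$. All these geodesics have length at most $\pi$.

**Lemma 5.2.** *Under the hypotheses of Proposition 5.1, $N_{\mathcal G}(p,q)\ge1$ for every generic pair.*

*Proof.* Suppose not, and put $b=\lfloor2(n-1)/5\rfloor$. Then $\Omega M$ has a CW model with finite $b$-skeleton $X$ and no cells of dimensions $b+1,\dots,2b$. So $H_k(\Omega M)=H_k(X)$ for $k\le2b$, with any coefficients. Since $M$ is a simply connected rational homology sphere, $\tilde H_k(\Omega M;\mathbb Q)=0$ for $k\le n-2$. Hence $\chi(X)=1$.

Fix a prime $\ell$, and let
$$\mathcal H=\bigoplus_{k\le b}H_k(\Omega M;\mathbb F_\ell)=H_*(X;\mathbb F_\ell).$$
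The Pontryagin product of two elements of $\mathcal H$ has degree at most $2b$, so it lies in $\mathcal H$. Thus $\mathcal H$ is a finite-dimensional connected Hopf subalgebra, and its dual is graded commutative.

By Borel's structure theorem [MM, Theorem 7.11], this dual is, as an algebra, a tensor product of exterior algebras on one odd-degree generator and truncated polynomial algebras $\mathbb F_\ell[x]/(x^{\ell^j})$ with $j\ge1$. Each factor has Euler characteristic $0$ or $\ell^j$. Since $\chi(X)=1$, there are no factors.

Thus $X$ is acyclic modulo every prime, and so $\tilde H_k(\Omega M;\mathbb Z)=0$ for $k\le2b$. The group $\pi_1(\Omega M)$ is abelian, so the Hurewicz theorem shows that $M$ is $(2b+1)$-connected. As $2b+1\ge n/2$, Poincaré duality makes $M$ a homotopy sphere. By Smale's theorem it is homeomorphic to $S^n$, a contradiction. ∎

*Proof of Proposition 5.1.* By Lemma 5.2, it suffices to bound the right side of (9). Fix $t\in(0,\pi)$. Write $s=\sin t$, $a=a(t)$ and $m=n/2$; here $m$ need not be an integer.

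**Step 1: one geodesic.** Suppose $(v,t)\in\mathcal G$ has index $k=\kappa(n-1)$. Lemma 4.1 and the AM–GM inequality give
$$|\det J_v(t)|\le s^{n-1}\prod_{i\le k}(\mu_i-1)\le\big[s^{1-\kappa}(\tau/k-s)^\kappa\big]^{n-1}.$$
By weighted AM–GM, the bracket is at most $\alpha(\kappa)s+\frac{2\tau}{3(n-1)}$, where
$$\alpha(\kappa)=(1-\kappa)(3/2)^{\kappa/(1-\kappa)}-\tfrac23\kappa.$$
The function $\alpha$ is convex, with $\alpha(2/5)=0.5195\ldots$ and $\alpha(4/5)=0.479\ldots$. Hence, for every $v$,
$$|\det J_v(t)|\,\mathbf 1_{\mathcal G}\le\Psi(\tau),\qquad\Psi(x)=\Big(0.52\,s+\frac{2x}{3(n-1)}\Big)^{n-1}.$$

**Step 2: averaging.** The function $\Psi$ is convex and increasing on $[0,\infty)$. Jensen's inequality and invariance of the Liouville measure give
$$\mathbb E_v\Psi(\tau)\le\mathbb E_v\Psi\big(a\,\mathrm{Ric}_E(v,v)\big).$$
By (2), at each point the list of eigenvalues of $\mathrm{Ric}_E$ is a convex combination of permutations of $(\frac\sigma2,\frac\sigma2,0,\dots,0)$. Let $Y=v_1^2+v_2^2$ for $v$ uniform on $S^{n-1}$. Its density on $[0,1]$ is $(m-1)(1-y)^{m-2}$. Using convexity again, together with $\sigma\le3n$ and $(\frac n{n-1})^{n-1}\le e$, we get
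$$\mathbb E_v\Psi(\tau)\le\mathbb E\,\Psi\big(\tfrac{3n}2aY\big)\le e\,\mathbb E(0.52\,s+aY)^{n-1}.\tag{12}$$

**Step 3: the numerical estimate.** We claim that $a\le\pi/2-0.7s^2$. Equality holds at $t=\pi$, and
$$(a+0.7s^2)'=\tfrac12s\,(t+2.8\cos t).$$
This derivative is clearly nonnegative for $t\le\pi/2$. For $t=\pi-x$ with $0\le x\le\pi/2$, the bound $\cos x\le1-0.4x^2$ gives $t+2.8\cos t\ge0.34-x+1.12x^2>0$. This proves the claim.

Put $A=0.52s$ and $B=1.571-0.7s^2\ge a$. Since $A\le0.39s^2+0.174$,
$$A+B\le1.745-0.31s^2.$$
The function $(1.745-0.31u)^3-3.4(1.571-0.7u)$ is convex on $[0,1]$ and negative at both endpoints. Therefore $(A+B)^3\le3.4B$. Enlarging the range of integration gives a beta integral:
$$\begin{aligned}\mathbb E(A+BY)^{n-1}&\le(m-1)\int_{-A/B}^1(A+By)^{2m-1}(1-y)^{m-2}\,dy\\&=\frac{(A+B)^{3m-2}}{B^{m-1}}\cdot\frac{\Gamma(m)\Gamma(2m)}{\Gamma(3m-1)}.\end{aligned}$$
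The first factor is at most $1.745\cdot3.4^{m-1}$. By Stirling's bounds, the second is at most
$$(3m-1)\,e^{1/(8m)}\sqrt{3\pi/m}\,(4/27)^m\le3\sqrt{3\pi m}\,(4/27)^m.$$
Insert these bounds in (12) and (9), and use $\pi/w_n\le\sqrt{\pi m}$. This yields
$$\nu(M)\le3\sqrt3\,\pi e\,\frac{1.745}{3.4}\,m\Big(\frac{13.6}{27}\Big)^m\le24\,m\,(0.71)^{2m}.\qquad∎$$

## 6. Proofs of Theorem A and Theorem B, part 3

*Proof of Theorem A.* By Theorem 2.1 we may assume that $M$ is a rational homology sphere. Since $n$ is even, $\chi(M)=2$. Formula (4) and Proposition 3.1, with $\sigma\le3n$, give
$$\nu(M)\ge\frac{3\,e^{-n/(2e)}}{(n+1)(n+3)}.$$
Suppose $M$ is not homeomorphic to $S^n$. Since $0.71\,e^{1/(2e)}<0.854$, Proposition 5.1 gives
$$1\le4n(n+1)(n+3)(0.854)^n.$$
At $n=100$ the right side is less than $(4.2\cdot10^6)(1.5\cdot10^{-7})<1$, and it decreases for $n\ge100$. This is a contradiction. ∎

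*Proof of Theorem B, part 3.* By Theorem 2.1, $M$ is a rational homology sphere. Part 1 gives $\nu(M)\ge\frac1{2(n-1)}$. If $M$ is not homeomorphic to $S^n$, Proposition 5.1 gives $1\le24n(n-1)(0.71)^n$. The right side is less than $0.6$ at $n=31$ and decreases thereafter. ∎

Proposition 5.1 also shows that an odd-dimensional counterexample to the globally pinched problem would have to have exponentially small $\nu(M)$.

## 7. Proof of Theorem C

Norms in this section are full tensor norms. Write
$$\mathrm{Ric}=\lambda g+r,\qquad R=U+W,\qquad U=\frac\lambda{n-1}I+\frac1{n-2}\,r\wedge g.$$
Here $r$ is trace free, $W$ is the Weyl tensor, and $\wedge$ is the Kulkarni–Nomizu product. We follow Huisken's approach [Hu], but use the seminorm
$$f=|r|+|W|$$
in place of a quadratic norm.

**The initial bound.** The tensor $E=R-(1-\frac1{12n})\frac\lambda{n-1}I$ has nonnegative sectional curvature and $\sigma=\lambda/12$. Averaging $|E_v|^2\le(\mathrm{tr}\,E_v)^2$ over standard Gaussian $v$ gives
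$$|\mathrm{Ric}_E|^2+\tfrac32|E|^2\le\sigma^2+2|\mathrm{Ric}_E|^2.$$
By (2), $|\mathrm{Ric}_E|^2\le\sigma^2/2$, and so $|E|\le\sigma$. Hence $f\le(1+2^{-1/2})\lambda/12<\lambda/7$.

**The ODE.** After rescaling time, Hamilton's ODE is $R'=\mathcal Q(R)$, where
$$\mathcal Q(R)_{ijkl}=\sum_{p,q}\big(\tfrac12R_{ijpq}R_{klpq}+R_{ipkq}R_{jplq}-R_{iplq}R_{jpkq}\big).$$
We use two standard facts [Hu, Br]: $\mathrm{Ric}(\mathcal Q(R))=\mathring R(\mathrm{Ric})$, and the polarized form $\langle\mathcal Q(R_1,R_2),R_3\rangle$ is totally symmetric. The first gives
$$\lambda'=\lambda^2+\frac{|r|^2}n,\qquad\langle r',r\rangle=\frac{n-2}{n-1}\lambda|r|^2-\frac2{n-2}\mathrm{tr}\,r^3+\langle\mathring Wr,r\rangle.$$
It also gives $\mathrm{Ric}(\mathcal Q(W))=0$ and $\mathrm{Ric}(\mathcal Q(U,W))=\frac12\mathring Wr$, which is trace free. By the symmetry,
$$\langle W',W\rangle=\langle\mathcal Q(W),W\rangle+\langle\mathcal Q(U,W),U\rangle=\langle\mathcal Q(W),W\rangle+\frac2{n-2}\langle\mathring Wr,r\rangle.$$
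Cauchy–Schwarz gives $|\mathcal Q(W)|\le\frac52|W|^2$ and $|\mathring Wr|\le|W||r|$. Thus, at almost every time,
$$f'\le\Big(\frac{n-2}{n-1}\lambda+\frac4{n-2}|r|\Big)|r|+\frac52f\,|W|.$$

Since $n\ge4$, we can choose $\theta$ with
$$\frac{n-2}{n-1}+\frac4{7(n-2)}<\theta<1.$$
Then $f'\le\theta\lambda f$ on a cone slightly larger than $\{f\le\lambda/7\}$. As $\lambda'\ge\lambda^2$, both $f/\lambda$ and $f/\lambda^\theta$ are nonincreasing there. For every $C>0$, the set
$$\mathcal F_C=\{R:\ \lambda\ge0,\ f\le\min(\lambda/7,\,C\lambda^\theta)\}$$
is therefore closed, convex, $O(n)$-invariant and preserved by the ODE. For each $\delta<1$, its elements are $\delta$-pinched outside a bounded set. In other words, $\mathcal F_C$ is a pinching set. For large $C$ it contains all curvature tensors of the initial metric.

Hamilton's convergence criterion [Br, Theorem 5.23] states that a metric of positive scalar curvature whose curvature tensors lie in a pinching set converges, under the rescaled Ricci flow, to a metric of constant positive curvature. This proves Theorem C. ∎
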